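\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\pair}[1]{\langle#1\rangle}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\adiv}{\widehat{\operatorname{div}}}
\newcommand{\Spec}{\operatorname{Spec}}
\def\qq{\mathbb{Q}}
\def\qbar{\overline{\mathbb{Q}}}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\cc{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\EE{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\cZ{\mathcal{Z}}

\begin{document}

\title[A uniform lower bound for Beilinson-Bloch heights]{A uniform lower bound for Beilinson-Bloch heights on abelian varieties}
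\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beilinson's index conjecture predicts the sign of the height of an algebraic cycle over a number field. We prove the predicted inequality, up to a constant depending only on dimension and degree, for the Ceresa cycles attached to cycles of any codimension on any abelian variety. In fact, in an arbitrary family this height is generically the sum of a N\'eron-Tate height, a big height and a bounded function. The main tool is a rigidity theorem: the b-divisor of a Deligne pairing of canonically metrized line bundles determines its metrics at the finite places up to a bounded error.
\end{abstract}

\maketitle

\section{Introduction}

Canonical metrics become singular when a family of varieties degenerates, and in general no single compactification of the parameter space records the singularities. J.I.~Burgos Gil, J.~Kramer and U.~K\"uhn \cite{bkk} showed, for the line bundle of Jacobi forms, that Chern-Weil theory survives if one uses all compactifications at once, that is, if one uses a b-divisor. M.~Jespers and R.~de Jong \cite{jj} proved the same for the Arakelov metric on a one-parameter family of curves. They identified the b-divisor with an admissible line bundle in the sense of S.~Zhang \cite{zh93}, and thus with a function on a skeleton. The adelic line bundles of X.~Yuan and S.~Zhang \cite{yz} give a framework for such results in all dimensions, and over $\zz$.

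One reason to want a Chern-Weil theory is that it turns positivity of curvature into positivity of heights over complex function fields. It is natural to ask how much of this positivity reaches number fields. For points and divisors the N\'eron-Tate height settles the matter. For cycles of higher codimension the expected answer is the index conjecture of A.~Beilinson \cite{be}. Let $X$ be a smooth projective variety of dimension $g$ over $\qbar$ with an ample class $L$, and let $z$ be a primitive, homologically trivial cycle of codimension $q\leq (g+1)/2$. The conjecture implies that
\begin{equation} \label{index}
(-1)^q \pair{z, L^{g+1-2q}z} \geq 0 \, ,
\end{equation}
where $\pair{\cdot,\cdot}$ is the Beilinson-Bloch height pairing \cite{be} \cite{bl}. We always divide heights by the degree of a field of definition.

In this paper $X$ will be an abelian variety $A$, for which the pairing exists unconditionally by work of K.~K\"unnemann \cite{ku}. Let $L$ be symmetric and ample. Put $Q=m^*L-p_1^*L-p_2^*L$ on $A\times A$, with $m$ the addition map, and let $\bar Q$ denote $Q$ with its canonical adelic metric. A cycle $V$ of dimension $d$ on $A$ has a homologically trivial Ceresa cycle $\mathrm{Ce}(V)=\frac12(V-[-1]_*V)$. Let $\mathcal F$ be the Fourier transform with kernel $e^Q$. K.~Gu \cite{gu} has proved the formula
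\begin{equation} \label{guformula}
h(V) := (-1)^d \pair{\mathrm{Ce}(V),\mathcal F\,\mathrm{Ce}(V)} = \frac{(-1)^d}{(2d+1)!}\, \bar Q^{2d+1}\cdot [V\times V] \, .
\end{equation}
He shows that $h(V)$ is a combination, with positive coefficients, of the numbers (\ref{index}) for the primitive parts of $V_1$, the component of $V$ of Beauville degree one. Accordingly he conjectures that $h(V)\geq 0$ for all $V$, see \cite[Conjecture~1.1]{gu}.

For $V=\sum a_iV_i$, with $a_i\in\zz$ and $V_i$ integral, write $|V|=\sum |a_i|\deg_L V_i$. Our main result is the following.

\begin{thm} \label{main}
Let $g$ and $\delta$ be positive integers. There is a constant $c(g,\delta)\geq 0$ with the following property. Let $A$ be an abelian variety of dimension $g$ over $\qbar$, let $L$ be a symmetric ample line bundle on $A$ with $L^g\leq\delta$, and let $V$ be a cycle on $A$, of any pure dimension, with $|V|\leq\delta$. Then
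\[ h(V) \geq -c(g,\delta) \, . \]
\end{thm}

The constant does not depend on the field of definition, on the reduction of $A$, or on the heights of $A$ and $V$.

\begin{cor} \label{lefschetz}
In Theorem \ref{main}, assume that $V$ has codimension $q\leq (g+1)/2$ and that $V_1$ is primitive. Then
\[ (-1)^q\pair{V_1,L^{g+1-2q}V_1} \geq -(g+1-2q)!\,c(g,\delta) \, . \]
\end{cor}

These results fall short of the conjecture, which asks for $c(g,\delta)=0$. We do not prove that, and we give no explicit value for the constant.

The closest earlier result is due to Z.~Gao and S.~Zhang \cite{gz1}. They treat a curve in its jacobian, where $h(V)$ is expressed in admissible invariants by \cite{zh10}. They show that on a dense open subset of the moduli space of curves of genus at least three this height dominates an ample height. The reason is that the associated b-divisor is big. K.~Dong \cite{do} has shown that this b-divisor is also nef. For a uniform statement one has to deal with every subvariety of every parameter space, and there bigness fails. Nefness alone does not bound a height from below. A non-torsion line bundle of degree zero on an elliptic curve is nef, and its height is unbounded in both directions. Moreover, on an open variety a b-divisor a priori determines a height only up to $o(h_H)$, with $h_H$ an ample height.

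We therefore determine the shape of the height in an arbitrary family. By a \emph{family of cycles} over a variety $S$ we mean an abelian scheme $\cA\to S$ with a symmetric, rigidified, relatively ample line bundle $L$, together with an integral linear combination $\cV$ of closed subschemes of $\cA$ that are flat over $S$ of the same pure relative dimension $d$.

\begin{thm} \label{structure}
Let $\cV$ be a family of cycles over a smooth variety $S$ over $\qbar$. There exist a variety $S'$ \'etale over $S$, and
\begin{itemize}
\item an abelian scheme $J\to S'$ with a section $P$ and a symmetric relatively ample $\qq$-line bundle $\Theta$,
\item a smooth surjective morphism $f\colon S'\to Y$ and an adelic $\qq$-line bundle $\bar N$ on $Y$ whose geometric part is big,
\end{itemize}
all defined over a number field, such that on $S'(\qbar)$ we have
\[ h(\cV_s) = \hat h_\Theta(P(s)) + h_{\bar N}(f(s)) + O(1) \, . \]
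\end{thm}

Here $\hat h_\Theta\geq0$ is the N\'eron-Tate height, and the cases where $J=0$ or where $Y$ is a point are allowed. The section $P$ comes from the part of Hodge level one of the normal function of $\mathrm{Ce}(\cV)$, and $f$ comes from the period map of the remaining part.

The relation between $P$ and $\cV$ is purely Hodge theoretic. It is not known to be induced by a correspondence, so it gives no direct information at the finite places. We obtain this information from the next theorem. Call an adelic $\qq$-line bundle on $S$ \emph{canonical} if it is a linear combination of Deligne pairings $\pair{\bar L_0,\ldots,\bar L_n}_{X/S}$ of the following kind: $X\to S$ is projective and flat of relative dimension $n$, and each $\bar L_i$ is the pullback, along an $S$-morphism from $X$ to an abelian scheme over $S$, of a symmetric rigidified line bundle with its invariant adelic metric.

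\begin{thm} \label{rigidity}
Let $S$ be a smooth variety over a number field. Let $\bar\Delta$ be a canonical adelic line bundle on $S$ with a nowhere vanishing section $\varphi$. Assume that $\log\|\varphi\|$ is bounded at one archimedean place. Then there are a dense open subset $U\subset S$ and an integer $e\geq1$ such that
\[ \big|\log\|\varphi(s)\|_v\big| \leq -\log|e|_v \]
for all $s\in U(\qbar)$ and all finite places $v$ of $\qbar$. In particular, if $\log\|\varphi\|$ is bounded at all archimedean places, then $h_{\bar\Delta}$ is bounded on $U(\qbar)$.
\end{thm}

This is a statement of the same type as Tate's theorem \cite{ta} on the variation of the canonical height. For heights of points on jacobians, that is, for $n=0$, the description of the metric that we use is due to O.~Biesel, D.~Holmes and R.~de Jong \cite{bhj}. See also \cite{bbhj} for the theta line bundle on the universal abelian variety.

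The proof of Theorem \ref{rigidity} has two parts. First we show that, after an alteration, all non-archimedean metrics of a canonical line bundle are given by one function on the skeleton of a regular model over $\zz$. This extends the picture of \cite{jj}. The b-divisor is the restriction of this function to the cones of characteristic zero. Second, we show that the Green's function of any integrable adelic line bundle is Lipschitz on such a skeleton. This is an arithmetic statement, and it follows from the existence of small sections. An algebraic point always lands within bounded distance of the cones of characteristic zero, which gives the theorem.

For Theorem \ref{structure} we split the normal function over $\cc$. R.~Hain's biextension metric turns the splitting into an isometry of line bundles. P.~Deligne's theorem on absolute Hodge classes gives control over the conjugates of this isometry, and this allows us to specialize it to a number field. Bigness of $\bar N$ is obtained by the method of Gao and Zhang \cite{gz1} \cite{gz2}.

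Section \ref{sec:adelic} collects what we need about adelic line bundles. Sections \ref{sec:lip} and \ref{sec:tor} contain the two ingredients of Theorem \ref{rigidity}, which is proved in Section \ref{sec:proofrig}. The Hodge theory is in Sections \ref{sec:biext} and \ref{sec:split}. Theorems \ref{structure} and \ref{main} are proved in the last two sections.

Varieties are quasi-projective and geometrically integral. For $X$ over a number field, $X(\cc)$ is the set of all morphisms $\Spec\cc\to X$. Line bundles are written additively. An isometry of $\qq$-line bundles is an isometry between suitable positive multiples.

\section{Adelic line bundles and their Green's functions} \label{sec:adelic}

Let $X$ be a smooth variety over a number field. A \emph{valued point} of $X$ is a point with values in a field equipped with a real valuation $v$. Examples are algebraic points together with a finite place, and real valuations of the function field. An adelic line bundle $\bar L$ on $X$ over $\zz$, in the sense of \cite{yz}, has a norm at each valued point and a continuous metric on $X(\cc)$. For a non-zero rational section $\varphi$ we call $u=-\log\|\varphi\|$ its \emph{Green's function}. Passing to generic fibers of models gives the \emph{geometric part} of $\bar L$, which is the b-divisor class referred to in the Introduction. We use the following facts from \cite{yz}.

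\smallskip
(A1) The function $u$ is a limit of Green's functions of models. Precisely, there is an effective arithmetic divisor $\bar D_0$ on a projective model, disjoint from $X$ and with Green's function $u_0$, such that for each $\epsilon>0$ some arithmetic $\qq$-divisor $\bar D_\epsilon$ on a normal projective model has a Green's function $u_\epsilon$ with $|u-u_\epsilon|\leq\epsilon u_0$ at all valued and complex points. The bundle is \emph{strongly nef} if the $\bar D_\epsilon$ can be taken nef, and \emph{integrable} if it is a difference of strongly nef bundles. See \cite[Chapters~2 and~3]{yz}.

\smallskip
(A2) A symmetric rigidified line bundle on an abelian scheme has an invariant adelic extension. It is integrable, and it computes the N\'eron-Tate height. Deligne pairings of integrable bundles exist and are integrable. Their norm at a point is the local Deligne pairing on the fiber over that point. See \cite[Sections~4.1, 4.6 and~6.1]{yz}.

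\smallskip
(A3) The volume of the geometric part of $\bar L$ is the limit of the volumes of any sequence of models converging to it. If it is positive, one calls the geometric part \emph{big}. In that case $h_{\bar L}\geq \epsilon h_H-c$ on a dense open subset, for an ample height $h_H$ and suitable $\epsilon,c>0$. See \cite[Sections~5.2 and~5.3]{yz}.

\smallskip
For a variety $T$ over a number field, call $\tau\in T(\cc)$ \emph{generic} if it lies over the generic point of $T$. The generic points are dense in $T(\cc)$, and they form one orbit under $\mathrm{Aut}(\cc)$.

\begin{lem} \label{geomtrivial}
Let $X\to T$ be smooth with geometrically connected fibers. Let $u$ be the Green's function of a nowhere vanishing section of an adelic line bundle on $X$. Assume that $u$ is bounded on $X_\tau$ for one generic $\tau\in T(\cc)$. Then:
\begin{itemize}
\item[(a)] for each generic $\tau$ and each $\epsilon>0$ we have $|u|\leq\epsilon u_0+O(1)$ on $X_\tau$;
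\item[(b)] $u$ vanishes at each valuation of the function field of $X$ that is trivial on the function field of $T$.
\end{itemize}
\end{lem}

\begin{proof}
We may take the models in (A1) to map to a projective model of $T$. Their generic fibers over $T$ are geometrically normal. On the given fiber we have $|u_\epsilon|\leq\epsilon u_0+O(1)$. Comparing growth along prime divisors gives $-\epsilon D_0\leq D_\epsilon\leq\epsilon D_0$ on that fiber, and hence on the generic fiber. It follows that $|u|\leq2\epsilon u_0+O(1)$ on $X_\tau$ for every generic $\tau$, and that $|u|\leq 2\epsilon u_0$ at the valuations in (b).
\end{proof}

The next lemma is the easier half of the volume identity in \cite{gz1}.

\begin{lem} \label{big}
Let $\bar N$ be an adelic $\qq$-line bundle on a smooth variety $Y$. Assume that at one archimedean place its metric is smooth, with curvature form $\omega$ semipositive everywhere and positive somewhere. Then the geometric part of $\bar N$ is big.
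\end{lem}

\begin{proof}
Work at that place, on a resolution of the model carrying $D_\epsilon$. As $u\leq u_\epsilon+\epsilon u_0$, the local weights of the metric, viewed as a metric on $D_\epsilon+\epsilon D_0$, are bounded above. They are plurisubharmonic on a dense Zariski open subset, so they extend plurisubharmonically. The volume of a line bundle is at least the mass of the top power of the absolutely continuous part of any positive current in its class \cite{bo}. So the volume of $D_\epsilon+\epsilon D_0$ is at least $\int\omega^{\dim Y}>0$. Now let $\epsilon\to0$ and use (A3).
\end{proof}

\section{Skeleta and a Lipschitz estimate} \label{sec:lip}

A \emph{regular nc-model} is a regular integral scheme $\cS$, projective and flat over $\zz$, together with a strict normal crossings divisor, called its boundary. The boundary may have vertical components. The \emph{skeleton} $\Sigma(\cS)$ is the cone complex with one cone $\rr_{\geq0}^k$ for each boundary stratum of codimension $k$.

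Let $S$ be the generic fiber of the complement of the boundary. A valued point $s$ of $S$ has a reduction $\xi\in\cS$. If $t_1,\ldots,t_k$ are local equations of the boundary components through $\xi$, we put
\[ \trop(s)=\big(v(t_1(s)),\ldots,v(t_k(s))\big)\in\Sigma(\cS) \, . \]
We write $|x|$ for the sum of the absolute values of the coordinates of a vector $x$.

Let $n=\dim S$, let $\xi$ be a closed point of $\cS$, and let $t_0,\ldots,t_n$ be a regular system of parameters at $\xi$. Each $x\in\rr_{\geq0}^{n+1}$ defines a \emph{monomial valuation} $v_x$ of the function field $F$. For non-zero $a\in\cO_{\cS,\xi}$, the number $v_x(a)$ is the largest $\lambda$ such that $a$ lies in the ideal generated by the monomials $t^\alpha$ with $\alpha\cdot x\geq\lambda$. One has
\begin{equation} \label{newton}
v_x(a)=\min_{\alpha\in I(a)}\alpha\cdot x
\end{equation}
for a finite set $I(a)\subset\zz_{\geq0}^{n+1}$, see \cite[Section~2]{mn}. Taking the boundary equations among the parameters, we see that each point of $\Sigma(\cS)$ is the image under $\trop$ of a monomial valuation.

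\begin{prop} \label{lipschitz}
Let $u$ be the Green's function of a non-zero rational section of an integrable adelic line bundle on a dense open subset of $S$. Then $x\mapsto u(v_x)$ is Lipschitz on $\rr_{\geq0}^{n+1}$.
\end{prop}

The proof rests on a multiplicity estimate for small sections. It is similar to the boundedness of Yuan's arithmetic Okounkov bodies \cite{yu}, but we need it uniformly in $x$.

Call $x$ \emph{irrational} if its coordinates are linearly independent over $\qq$. For such $x$ and for $a\in F^\times$ there is a unique $\alpha_x(a)\in\zz^{n+1}$ with $v_x(a)=\alpha_x(a)\cdot x$. For fixed $a$ this vector takes only finitely many values, by (\ref{newton}).

Let $p$ be the residue characteristic of $\xi$. Then $\alpha_x(p)\neq0$. Choose an index $i$ where this vector has a non-zero entry, and let $z=(z_1,\ldots,z_n)$ be the list of the $t_j$ with $j\neq i$. The values of $p,z_1,\ldots,z_n$ are linearly independent over $\qq$. Hence the terms of a polynomial in $\zz[z]$ have distinct values. In particular $z$ is a transcendence basis of $F$. Let $\bar H$ be the hyperplane at infinity of $\mathbb P^n_\zz\supset\Spec\zz[z]$, with Green's function $1+\log\max(1,|z_1|,\ldots,|z_n|)$ at the complex points. We compare arithmetic divisors on a common normal model of $F$.

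\begin{lem} \label{multiplicity}
There is a constant $C$, independent of the irrational vector $x$, such that $|\alpha_x(a)|\leq Cb$ whenever $a\in F^\times$ and $b\geq1$ satisfy $\adiv(a)+b\bar H\geq0$.
\end{lem}

\begin{proof}
The function $a$ is regular on a scheme that is proper over $\Spec\zz[z]$, so it is integral over $\zz[z]$. At complex points we have $|a|\leq \exp(b)\max(1,|z_j|)^b$. Let $r=[F:\qq(z)]$, and let $\sum c_ja^j=0$ be the characteristic equation of $a$. Then $c_j\in\zz[z]$ and
\[ |c_j|\leq 2^r\exp(rb)\max(1,|z_1|,\ldots,|z_n|)^{rb} \, . \]
So $c_j$ has degree at most $rb$, and its coefficients are integers of absolute value at most $2^r\exp(rb)$. If $c_j\neq0$, its value is therefore that of a monomial in $p,z_1,\ldots,z_n$ with exponents $O(b)$. Thus $|\alpha_x(c_j)|=O(b)$.

Two non-zero terms of the characteristic equation have the same value. This gives $(k-j)\alpha_x(a)=\alpha_x(c_j)-\alpha_x(c_k)$ for some $j\neq k$, and the bound follows. It is uniform in $x$ because there are only finitely many possibilities for $\alpha_x(p)$ and $z$.
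\end{proof}

\begin{proof}[Proof of Proposition \ref{lipschitz}]
We may assume that the bundle is strongly nef. Let $\bar D_\epsilon$, for $\epsilon\leq1$, be nef approximations as in (A1). They are all bounded above by one arithmetic divisor.

Every arithmetic divisor on a model of $F$ is bounded above by $\adiv(w)+b\bar H$ for some non-zero $w\in\zz[z]$ and some $b\geq1$. Indeed, each of its components maps into a proper closed subset of $\mathbb P^n_\zz$, and increasing $b$ takes care of the archimedean constants. So we can fix $w$ and $b$ with $\bar D_\epsilon\leq\adiv(w)+b\bar H$ for all $\epsilon$.

Fix $\epsilon$, and choose an ample arithmetic divisor $\bar E$ on the model carrying $\bar D_\epsilon$, with $\bar E\leq\adiv(w')+b'\bar H$. For rational $\eta>0$ the divisor $\bar D_\epsilon+\eta\bar E$ is ample. By the arithmetic Nakai-Moishezon theorem \cite{zh95} \cite{mo}, some multiple $k(\bar D_\epsilon+\eta\bar E)$ with $k\eta\in\zz$ is generated by finitely many sections $a_j\in F^\times$ of supremum norm at most one. The Green's function of $\bar D_\epsilon+\eta\bar E$ at $v_x$ is therefore
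\[ \frac1k\max_j\big(-v_x(a_j)\big) \, . \]
This function of $x$ is continuous and piecewise linear with rational slopes. At an irrational $x$ its gradient is one of the vectors $-\alpha_x(a_j)/k$. We apply Lemma \ref{multiplicity} to $a_jw^k(w')^{k\eta}$ and find that the gradient has size at most
\[ C(b+\eta b')+|\alpha_x(w)|+\eta|\alpha_x(w')| \, . \]
Irrational vectors are dense, and only finitely many bases $z$ occur. So the function has Lipschitz constant at most $C_1+\eta C_2$, where $C_1$ is independent of $\epsilon$ and $\eta$, and $C_2$ is independent of $\eta$. Let first $\eta\to0$, and then $\epsilon\to0$.
\end{proof}

\section{Toroidal metrics and Deligne pairings} \label{sec:tor}

In this section only the norms at valued points play a role. A function on a skeleton is called \emph{conical} if it is homogeneous of degree one on each cone.

\begin{definition}
Let $\cS$ and $S$ be as in Section \ref{sec:lip}. An adelic $\qq$-line bundle on $S$ is \emph{toroidal on $\cS$} if its underlying bundle extends to a $\qq$-line bundle $\cM$ on $\cS$, and there is a continuous conical function $\Phi$ on $\Sigma(\cS)$, such that
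\[ -\log\|\cdot\|_s=-\log\|\cdot\|_{\cM,s}+\Phi(\trop(s)) \]
at all valued points $s$. Here $\|\cdot\|_{\cM}$ is the norm defined by the model $\cM$.
\end{definition}

Let $D_1,D_2$ be divisors of degree zero on a family of smooth curves. Their Deligne pairing carries the N\'eron metric, which comes from the flat metrics on the $\cO(D_i)$. Up to sign, it is isometric to the pullback along $(D_1,D_2)$ of the Poincar\'e bundle of the jacobian with its invariant metric. See \cite{mb} and \cite[Section~6.5]{yz}. The following is essentially contained in \cite{bhj}.

\begin{lem} \label{curves}
Let $\cX$ be a regular nc-model, and let $\mathcal C\to\cX$ be a proper nodal curve that is smooth away from the boundary. Let $D_1,D_2$ be linear combinations, of degree zero, of sections through the smooth locus. Then $\pair{\cO(D_1),\cO(D_2)}$ with its N\'eron metric is toroidal on $\cX$.
\end{lem}

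\begin{proof}
Take for $\cM$ the Deligne pairing along $\mathcal C\to\cX$. At a valued point $s$, the logarithms of the N\'eron norm and the model norm differ by the Green's function $g_\Gamma(D_1,D_2)$ of the metrized dual graph $\Gamma$ of the reduction \cite{zh93}.

\'Etale locally a node has an equation $yy'=a$, where $a$ is a unit times a monomial in the boundary equations. So the edge lengths of $\Gamma$ are linear forms in $\trop(s)$. The graph with these labels is constant along a stratum, and passing to a face of the cone contracts the edges whose length becomes zero. Finally, $g_\Gamma(D_1,D_2)$ is a linear combination of effective resistances. These are homogeneous of degree one in the edge lengths, and they are continuous also when some of the lengths tend to zero.
\end{proof}

\begin{lem} \label{pushforward}
Let $\pi\colon\cX\to\cS$ be a log smooth morphism of regular nc-models, of relative dimension $n$, such that the boundary of $\cX$ is the inverse image of that of $\cS$. Let $\bar L_0,\ldots,\bar L_n$ be integrable and toroidal on $\cX$. Then $\pair{\bar L_0,\ldots,\bar L_n}$ is toroidal on $\cS$.
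\end{lem}

\begin{proof}
Let $(\cL_i,\Phi_i)$ describe $\bar L_i$. Away from the boundary $\pi$ is smooth, so the Deligne pairing of the $\cL_i$ is defined there. Extend it to a $\qq$-line bundle $\cM$ on $\cS$.

Assume first that the $\Phi_i$ are piecewise linear with rational slopes. We can choose projective subdivisions of the two skeleta such that the $\Phi_i$ are linear on the new cones of $\Sigma(\cX)$, the new cones of $\Sigma(\cS)$ are regular, and cones map onto cones. The resulting morphism of toroidal blow-ups $\cX'\to\cS'$ is flat; see \cite[Section~4]{ak} and \cite{ka}. The norms of $\bar L_i$ come from a $\qq$-line bundle on $\cX'$. So the norms of the pairing come from a $\qq$-line bundle on $\cS'$, which agrees with $\cM$ away from the boundary. It thus differs from the pullback of $\cM$ by a boundary divisor of $\cS'$. This divisor corresponds to a piecewise linear function on $\Sigma(\cS)$, as required.

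In general, approximate each $\Phi_i$ by a rational piecewise linear function $\Phi_i'$, with $|\Phi_i(y)-\Phi_i'(y)|\leq\epsilon_i|y|$. The assumption on the boundaries gives $|\trop(y)|\leq C|\trop(s)|$ for all valued points $y$ above $s$. Replacing $\Phi_i$ by $\Phi'_i$ changes the logarithm of the norm at $s$ by the integral of $\Phi_i-\Phi_i'$ over the fiber, against the mixed Monge-Amp\`ere measure of the other factors. These factors are integrable, so the total variation of the measure is bounded independently of $s$. The change is therefore $O(\epsilon_i|\trop(s)|)$.

We replace the factors one at a time, choosing each $\epsilon_i$ after the earlier replacements have been made. For every $\epsilon>0$ we obtain a piecewise linear function on $\Sigma(\cS)$ that describes the norms of the pairing, relative to $\cM$, up to an error $\epsilon|\trop(s)|$. Since $\trop$ is surjective, these functions converge locally uniformly. Their limit is the required function $\Phi$.
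\end{proof}

\begin{prop} \label{toroidal}
Let $\bar\Delta$ be a canonical adelic $\qq$-line bundle on a variety $S$. Then $\bar\Delta$ is toroidal on a regular nc-model of some variety $S'$ that is \'etale over $S$.
\end{prop}

\begin{proof}
We may repeatedly replace $S$ by a variety \'etale over it, enlarging the ground field if necessary. Over a dense open subset the Deligne pairing is additive in the cycle of $X$, and a generically finite cover of $X$ multiplies it by the degree. So we may assume that each of the finitely many $X\to S$ in the definition of $\bar\Delta$ has geometrically integral fibers, and we may replace $X$ by alterations.

Let $\cA\to S$ be one of the abelian schemes involved, and let $L$ be a symmetric rigidified line bundle on it, with associated homomorphism $\lambda_L\colon\cA\to\cA^\vee$. Every abelian variety is a quotient of a jacobian. So we may assume that there are a smooth pointed curve $C\to S$ of genus at least two, with jacobian $\mathrm{Jac}$, and a homomorphism $\iota\colon\cA\to\mathrm{Jac}$ with finite kernel. Since $\iota^\vee$ is surjective, we have $k\lambda_L=\iota^\vee\circ\iota'$ for some $k\geq1$ and some $\iota'\colon\cA\to\mathrm{Jac}$. Then $2k\bar L$ is the pullback of the invariant Poincar\'e bundle along $(\iota,\iota')$.

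After an alteration of $X$, the finitely many resulting maps $X\to\mathrm{Jac}$ are represented by divisors of degree zero supported on sections of $C_X\to X$. Each $\bar L_i$ is then a rational multiple of a N\'eron pairing of two such divisors.

Give these sections positive weights with sum at most one, so that they are allowed to meet. The moduli stack of weighted pointed stable curves is proper over $\zz$ \cite{has}. Hence, after a further alteration, there is a projective model $\cX\to\cS$ of $X\to S$ over which $C_X$ extends to a nodal curve with all sections in the smooth locus. The singular fibers lie over a proper closed subset $W\subset\cS$. We enlarge $W$ so that it contains the complement of $S$ in $\cS_\qq$.

Now use the following form of de Jong's theorem, see \cite[Section~4.3]{te} and \cite[Theorem~3.5]{it}. Given a dominant morphism of projective schemes over $\zz$ and a nowhere dense closed subset of the source, there are regular projective alterations of source and target, with strict normal crossings boundaries, between which the morphism is log smooth. Moreover the boundary of the new source is the union of the inverse images of the given subset and of the boundary of the new target.

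We apply this to the disjoint union of the $\cX$ and the inverse image of $W$. We obtain log smooth morphisms $\cX'\to\cS'$ for which no boundary component of $\cX'$ dominates $\cS'$. By log smoothness the boundary of $\cX'$ is then the inverse image of that of $\cS'$. Lemma \ref{curves} shows that the $\bar L_i$ are toroidal on $\cX'$, and Lemma \ref{pushforward} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{rigidity}} \label{sec:proofrig}

Let $u=-\log\|\varphi\|$. By Lemma \ref{geomtrivial}(b), with $T$ the spectrum of the ground field, $u$ vanishes at all valuations of the function field that are trivial on $\qq$. This property persists under finite extensions of the function field. By Proposition \ref{toroidal} we may therefore assume that $\bar\Delta$ is toroidal on a regular nc-model $\cS$ of $S$, with model $\cM$.

The divisor of $\varphi$ as a section of $\cM$ is the sum of a boundary divisor and a vertical divisor. The first contributes a conical function of $\trop(s)$ to $u(s)$. The contribution of the second is at most $v(e_0)$ in absolute value, for some integer $e_0\geq1$, and we subtract it from $u$. Thus we may assume that
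\[ u=\Phi\circ\trop \]
for a conical function $\Phi$ on $\Sigma(\cS)$. The new $u$ is still the Green's function of an integrable adelic $\qq$-line bundle, and it still vanishes at valuations that are trivial on $\qq$.

Apply Proposition \ref{lipschitz} at one closed point of each stratum. We find that $\Phi$ is Lipschitz on each of the finitely many cones, say with constant $C$.

Now let $s$ be an algebraic point, and let $v$ be a place above the prime $p$. Let $\xi\in\cS$ be the reduction of $s$. Complete the boundary equations at $\xi$ to a regular system of parameters. Let $x$ be the vector $\trop(s)$, with weight zero on the additional parameters. Then $u(s)=\Phi(x)=u(v_x)$.

Only finitely many primes lie under a vertical stratum. If $p$ is not one of them, then the stratum of $\xi$ has generic point of characteristic zero. In that case $v_x$ is trivial on $\qq$, and $u(s)=0$.

For arbitrary $p$, the definition of $v_x$ gives $v_x(p)\leq v(p)$. By (\ref{newton}) there is an $\alpha\in I(p)$ with $\alpha\cdot x\leq v(p)$. Let $x^0$ be obtained from $x$ by setting to zero the coordinates where $\alpha$ is non-zero. Then
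\[ |x-x^0|\leq v(p) \, , \qquad 0\leq v_{x^0}(p)\leq\alpha\cdot x^0=0 \, . \]
So $v_{x^0}$ is trivial on $\qq$, and $\Phi(x^0)=u(v_{x^0})=0$. We conclude that
\[ |u(s)|=|\Phi(x)-\Phi(x^0)|\leq C\,v(p) \, . \]
This gives the integer $e$. Summing over the places gives the statement about heights. \qed

\section{The biextension metric} \label{sec:biext}

Let $S$ be a smooth complex variety and let $(\HH,\psi)$ be a polarized variation of integral Hodge structure of weight $-1$ on $S$. An admissible normal function $\nu$ is an extension
\[ 0\to\HH\to\EE\to\zz\to0 \]
of admissible variations of mixed Hodge structure. It has a class $[\nu]\in H^1(S,\HH_\qq)$. It also defines a section of the flat torus bundle $\HH_\rr/\HH_\zz$, with derivative $d\nu\colon TS\to\HH_\rr$. By Griffiths transversality $d\nu$ takes values in the real points of $\HH^{-1,0}\oplus\HH^{0,-1}$, and its first component is complex linear. If $[\nu]=0$, then by the theorem of the fixed part \cite{sz} a multiple of $\nu$ comes from a constant extension by a constant subvariation. In particular $d\nu=0$.

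Let $\bar\cB(\nu)$ be Hain's hermitian holomorphic line bundle, the pullback of the Poincar\'e biextension along $(\nu,\psi\nu)$. It is quadratic in $\nu$, additive in orthogonal direct sums, and compatible with pullback. Its curvature form is a fixed multiple of $\psi(d\nu,d\nu)$. This form is semipositive, and its kernel is $\ker d\nu$. See \cite{ha90}, \cite[Section~13]{ha13} and \cite{gz1}.

Now let $\cV$ be a family of cycles of dimension $d<g$, and put $\cZ=\cV-[-1]_*\cV$. We define
\begin{equation} \label{defG}
\bar\cG=\frac{(-1)^d}{4\,(2d+1)!}\,\pair{\bar Q,\ldots,\bar Q}_{\cZ\times_S\cZ/S} \, ,
\end{equation}
with $2d+1$ entries. Over a number field this is a canonical adelic $\qq$-line bundle. Since $[-1]\times\mathrm{id}$ changes the sign of $\bar Q$, formula (\ref{guformula}) gives $h_{\bar\cG}(s)=h(\cV_s)$. Over $\cc$, formula (\ref{defG}) defines a $\qq$-line bundle with a continuous metric.

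Over $\cc$, let $\HH$ be the variation of weight $-1$ with fibers $H_{2d+1}(\cA_s,\zz)(-d)$. It is polarized by the $(2d+1)$-st exterior power of the Riemann form of $L$, taken with the appropriate sign. Let $\nu$ be the normal function of $\cZ$. It is admissible by \cite{sa}.

\begin{prop} \label{isometry}
There is a rational number $\kappa>0$, depending only on $g$ and $d$, and a holomorphic isometry $\bar\cG\cong\kappa\,\bar\cB(\nu)$ on $S$.
\end{prop}

\begin{proof}
We use the archimedean part of the construction in \cite[Section~3]{gu}. Both metrics are continuous. So by Riemann's extension theorem it suffices to find the isometry on a dense Zariski open subset.

Choose general rational sections $\ell_0,\ldots,\ell_{2d}$ of $Q$. After shrinking $S$, their divisors meet $|\cZ_s|\times\cA_s$ and $|\cZ_s|\times|\cZ_s|$ properly in all fibers. Put
\[ \mathcal W=p_{2*}\big(p_1^*\cZ\cdot\operatorname{div}\ell_0\cdots\operatorname{div}\ell_{2d}\big) \, . \]
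This is a family of homologically trivial cycles of dimension $g-d-1$, disjoint from $\cZ$.

Form the star product of the functions $-\log\|\ell_i\|$ on $\cZ_s\times\cA_s$, and push it forward along $p_2$. The result is a Green current $\gamma_s$ for $\mathcal W_s$. Its curvature is the pushforward of $c_1(\bar Q)^{2d+1}$. This vanishes, because each term of $c_1(\bar Q)$ contains one differential from the first factor, and $\cZ_s$ has real dimension $2d$. By the projection formula for star products \cite{gs} we have
\[ -\log\|\pair{\ell_0,\ldots,\ell_{2d}}\|(s)=\int_{\cZ_s}\gamma_s \, . \]
The right hand side is the archimedean height pairing of $\cZ_s$ and $\mathcal W_s$.

Hain \cite[Section~3]{ha90} shows that, up to sign, this pairing is the logarithm of the norm of the biextension defined by the two cycles. Over a dense Zariski open subset these biextensions form a nowhere vanishing holomorphic section of the pullback of the Poincar\'e biextension along $(\nu,\nu_{\mathcal W})$. The correspondence $Q^{2d+1}/(2d+1)!$ acts on $H_{2d+1}$ as $\pm\psi$, so $\nu_{\mathcal W}=\pm(2d+1)!\,\psi\nu$. Matching the two sections gives the isometry, with a universal non-zero $\kappa$.

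To find the sign of $\kappa$, take a polarized product $A=B\times B'$ with $\dim B=d$, and $\cV_s=B\times\{s\}$ for $s\in B'$. The degree of $Q^{2d}$ on $B\times B$ has sign $(-1)^d$. So $\bar\cG$ has the curvature of a positive multiple of $\bar L|_{B'}$. As $\bar\cB(\nu)$ is semipositive, $\kappa>0$.
\end{proof}

\section{Splitting the normal function} \label{sec:split}

We keep the complex family of the previous section. We replace $S$ by a finite \'etale cover such that the monodromy of $\HH$ is trivial modulo $3$ and the algebraic monodromy group of $\EE$ is connected.

We use the following theorem of Y.~Andr\'e \cite{an}: the connected algebraic monodromy group of an admissible variation is a normal subgroup of its generic Mumford-Tate group. The monodromy group of $\HH$ is reductive. So the unipotent radical of the monodromy group of $\EE$ is a group of translations, and by Andr\'e's theorem it defines a subvariation $\HH^u\subset\HH_\qq$.

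Say that a variation has \emph{level one} if only the types $(-1,0)$ and $(0,-1)$ occur in it. Let $\HH_1$ be the largest subvariation of $\HH^u$ of level one. Let $\HH_2$ be its orthogonal complement in $\HH^u$, and let $\HH_0$ be the orthogonal complement of $\HH^u$. Working with normal functions tensored with $\qq$, we have
\[ \HH_\qq=\HH_0\oplus\HH_1\oplus\HH_2 \, , \qquad \nu=\nu_0+\nu_1+\nu_2 \, . \]
Let $\EE_i$ be the extension given by a multiple of $\nu_i$. The monodromy group of $\EE_0$ is reductive, so $[\nu_0]=0$. The monodromy group of $\EE_2$ contains all translations by $\HH_2$.

The next lemma is an instance of the rank formula of Gao and Zhang \cite{gz2}, which extends \cite{ga}. We include their argument in the case we need.

\begin{lem} \label{nondegenerate}
At a general point of $S$, the kernel of $d\nu_2$ is the tangent space to the fiber of the period map of $\EE_2$.
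\end{lem}

\begin{proof}
The fibers of the period map are clearly tangent to the kernel. Conversely, take a Hodge generic point at which $d\nu_2$ has maximal rank. Let $\Lambda$ be the germ at this point of the level set of $\nu_2$ in flat coordinates. It is a complex submanifold with tangent spaces $\ker d\nu_2$. Let $X$ be its Zariski closure. It suffices to show that the period map is constant on $X$.

Let $M$ be the connected algebraic monodromy group of $\EE_2$ on the smooth locus of $X$. Since $X$ contains a Hodge generic point, $M$ is normal in the generic Mumford-Tate group of $\EE_2$ on $S$. So the translations in $M$ define a subvariation $\mathbb U\subset\HH_2$ on $S$.

Let $D_M$ be the weak Mumford-Tate domain of $M$, which receives the lifted period map $\phi$ of $X$. It fibers over a domain $D_M'$ of pure Hodge structures, with fibers of dimension $\frac12\operatorname{rk}\mathbb U$. The Ax-Schanuel theorem for variations of mixed Hodge structure \cite{ch} \cite{gk} gives
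\[ \dim X+\dim\overline{\phi(\Lambda)}^{\mathrm{Zar}}\geq\dim\Lambda+\dim D_M \, . \]
Along $\Lambda$, a fixed flat real lift of $1\in\zz$ lies in $F^0\EE_2$. This is an algebraic condition on the period point, and under it the Hodge filtration of $\EE_2$ is determined by that of $\HH_2$. So the Zariski closure of $\phi(\Lambda)$ has dimension at most $\dim D_M'$. We get
\[ \dim X-\dim\Lambda\geq\tfrac12\operatorname{rk}\mathbb U \, . \]

On $X$ the extension $\EE_2/\mathbb U$ has reductive monodromy, so $d\nu_2$ maps $TX$ into $\mathbb U_\rr$. At a point of $\Lambda$ where $X$ is smooth, this gives $\dim X-\dim\Lambda\leq\operatorname{rk}\mathbb U^{-1,0}$. The two inequalities show that $\mathbb U$ has level one. By the choice of $\HH_1$ we have $\mathbb U=0$.

The generic Mumford-Tate group contains all translations by $\HH_2$. Their commutators with the normal subgroup $M$ are translations in $M$, so they are trivial. Hence $M$ acts trivially on $\HH_2$. It then consists of translations, so it is trivial. By the theorem of the fixed part the period map is constant on $X$.
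\end{proof}

We now construct over $\cc$ the objects of Theorem \ref{structure}. The variation $\HH_1$ is the first homology of a polarized abelian scheme $J\to S$. A multiple of the admissible normal function $\nu_1$ is an algebraic section $P$ of $J$ \cite{sa}. In level one Hain's biextension is the usual Poincar\'e bundle with its invariant metric. So there is a symmetric relatively ample $\qq$-line bundle $\Theta$ on $J$ with
\[ \kappa\,\bar\cB(\nu_1)\cong P^*\bar\Theta \, . \]

By \cite{bbt}, the period map of $\EE_2$ is a dominant algebraic morphism followed by a closed analytic immersion into an arithmetic quotient of the period domain. By our choice of level we may take the arithmetic group to act freely, so that $\EE_2$ is pulled back from the quotient. We shrink $S$, factor the morphism through one with connected general fibers, and base change along a multisection. After replacing $S$ by a variety \'etale over it, we have a smooth morphism
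\[ f\colon S\to Y \]
with connected fibers and a section $\sigma$. Here $Y$ is smooth and generically finite over the period image, and $\EE_2\cong f^*\sigma^*\EE_2$. Put
\begin{equation} \label{defDelta}
\bar N=\sigma^*(\bar\cG-P^*\bar\Theta) \, , \qquad \bar\Delta=\bar\cG-P^*\bar\Theta-f^*\bar N \, .
\end{equation}

The data $S,\cA,L,\cV,J,\Theta,P,f,\sigma$ are algebraic, so we can conjugate them by any $\rho\in\mathrm{Aut}(\cc)$. Let $\bar N_\rho$ and $\bar\Delta_\rho$ be the hermitian $\qq$-line bundles that (\ref{defG}) and (\ref{defDelta}) attach to the conjugate data.

\begin{prop} \label{complex}
\begin{itemize}
\item[(a)] A positive multiple of $\bar\Delta$ has a holomorphic section of norm one. The curvature of $\bar N$ is positive at some point.
\item[(b)] For all $\rho\in\mathrm{Aut}(\cc)$, the curvature of $\bar\Delta_\rho$ is zero and that of $\bar N_\rho$ is semipositive.
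\end{itemize}
\end{prop}

\begin{proof}
Since $[\nu_0]=0$, the hermitian $\qq$-line bundle $\bar\cB(\nu_0)$ is constant. Proposition \ref{isometry} then gives $\bar\cG-P^*\bar\Theta\cong\kappa\,\bar\cB(\nu_2)$. The right hand side is isometric to its own pullback along $\sigma\circ f$. This proves the first statement of (a). By Lemma \ref{nondegenerate}, the curvature of $f^*\bar N\cong\kappa\,\bar\cB(\nu_2)$ has generic rank $\dim Y$. This proves the second.

For (b), let $\HH_\rho$ and $\nu_\rho$ be the variation and the normal function of the conjugate family. Conjugation identifies the $\ell$-adic local systems underlying $\HH$ and $\HH_\rho$, together with their polarizations. It also identifies the $\ell$-adic classes of $\nu$ and $\nu_\rho$, since these are components of the cycle class of $\cZ$. The same holds for the classes of $P$ and its conjugate $P^\rho$.

The projectors onto the $\HH_i$ and the isomorphism $H_1(J_s,\qq)\cong\HH_{1,s}$ are Hodge classes on the abelian varieties $\cA_s\times\cA_s$ and $J_s\times\cA_s$. By Deligne's theorem \cite{de}, the conjugate of a Hodge class on an abelian variety, taken in $\ell$-adic cohomology, is again a rational Hodge class. We therefore get an orthogonal decomposition of $\HH_{\rho,\qq}$ into subvariations $\HH_{\rho,i}$, compatible with the $\ell$-adic identifications. Moreover $\HH_{\rho,1}$ is the first homology of $J^\rho$ with its polarization. The components $\nu_{\rho,i}$ have the following properties, each of which can be checked $\ell$-adically:
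\begin{itemize}
\item $[\nu_{\rho,0}]=0$;
\item the appropriate multiple of $\nu_{\rho,1}$ has the same class as $P^\rho$;
\item the local system $\EE_{\rho,2}$ is trivial on the fibers of $f^\rho$.
\end{itemize}

Now apply the theorem of the fixed part to each of these. The first gives $d\nu_{\rho,0}=0$. The second shows that $\kappa\,\bar\cB(\nu_{\rho,1})$ and $(P^\rho)^*\bar\Theta^\rho$ have the same curvature. The third shows that $\EE_{\rho,2}$ is constant along the fibers of $f^\rho$, so that the curvature $\omega$ of $\kappa\,\bar\cB(\nu_{\rho,2})$ is pulled back from $Y^\rho$. By Proposition \ref{isometry} for the conjugate family, $\bar N_\rho$ has curvature $(\sigma^\rho)^*\omega\geq0$, and $\bar\Delta_\rho$ has curvature $\omega-(\sigma^\rho\circ f^\rho)^*\omega=0$.
\end{proof}

\section{Proof of Theorem \ref{structure}} \label{sec:proofstr}

If $d=g$ then $h(\cV_s)=0$ and there is nothing to prove. So assume $d<g$. Let $K\subset\cc$ be a number field over which the family is defined, and apply Section \ref{sec:split} to its base change to $\cc$.

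The resulting data are defined over a finitely generated extension of $K$. After enlarging $K$, we can spread them out over a smooth $K$-variety $T$. We get an \'etale morphism $\mathbf S\to S\times T$, a smooth $T$-morphism $f\colon\mathbf S\to\mathbf Y$ with a section $\sigma$, and a triple $(J,\Theta,P)$ over $\mathbf S$. We may assume that $\mathbf S$ and $\mathbf Y$ are smooth over $T$ with geometrically connected fibers. The original complex data are the fiber over a generic point $\tau_1\in T(\cc)$.

Formula (\ref{defDelta}) now defines canonical adelic $\qq$-line bundles $\bar N$ on $\mathbf Y$ and $\bar\Delta$ on $\mathbf S$. Their archimedean metrics are smooth, by Proposition \ref{isometry}. Their restrictions to the fibers over the generic points of $T(\cc)$ are the bundles $\bar N_\rho$ and $\bar\Delta_\rho$.

By Proposition \ref{complex}(a), some multiple $k\bar\Delta$ has a holomorphic section $\varphi$ of norm one on $\mathbf S_{\tau_1}$. This section is algebraic. Indeed, its ratio with an algebraic frame is a holomorphic function whose absolute value is the inverse of the norm of the frame. By (A1) this function has moderate growth at the boundary, so it is rational. Replacing $T$ by a suitable variety dominating it, we may assume that $\varphi$ is a nowhere vanishing algebraic section of $k\Delta$ on all of $\mathbf S$. Let $u=-\log\|\varphi\|$.

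We claim that $u$ is constant on each fiber of $\mathbf S(\cc)\to T(\cc)$. Let first $\tau$ be generic. By Proposition \ref{complex}(b), $u$ is pluriharmonic on $\mathbf S_\tau$. Since $u=0$ on $\mathbf S_{\tau_1}$, Lemma \ref{geomtrivial}(a) shows that $u$ has less than logarithmic growth on $\mathbf S_\tau$. Its pullback to any smooth connected algebraic curve in $\mathbf S_\tau$ therefore extends harmonically to the completion, and is constant. So $u$ is constant on $\mathbf S_\tau$. The claim for all $\tau$ follows, because $u$ is continuous, the generic points are dense, and $\mathbf S(\cc)\to T(\cc)$ is a submersion with connected fibers.

In the same way, the curvature of $\bar N$ is semipositive on every fiber $\mathbf Y_\tau$. By Proposition \ref{complex}(a) it is positive at some point of $\mathbf Y_\tau$ for all $\tau$ near $\tau_1$.

Choose an algebraic point $\tau_0$ near $\tau_1$, and put $S'=\mathbf S_{\tau_0}$ and $Y=\mathbf Y_{\tau_0}$. These are varieties over a number field, and $S'$ is \'etale over $S$. By Lemma \ref{big}, the geometric part of $\bar N|_Y$ is big. By the claim, $\|\varphi\|$ is constant on $S'$ at each archimedean place. Theorem \ref{rigidity} shows that
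\[ h_{\bar\Delta}(s)=h(\cV_s)-\hat h_\Theta(P(s))-h_{\bar N}(f(s)) \]
is bounded on a dense open subset of $S'$. We replace $S'$ by this subset and $Y$ by its image. \qed

\section{Proof of Theorem \ref{main}} \label{sec:proofmain}

We first show that $h(\cV_s)$ is bounded below for every family of cycles over a scheme $S$ of finite type over $\qbar$. By noetherian induction it suffices to prove this on a dense open subset, when $S$ is a smooth variety. Apply Theorem \ref{structure}. The N\'eron-Tate height is non-negative, and $h_{\bar N}$ is bounded below on a dense open subset of $Y$ by (A3). So $h(\cV_s)$ is bounded below on a dense open subset of $S'$. The image of this subset in $S$ is open and dense.

It remains to see that the triples $(A,L,V)$ in the theorem are the fibers of finitely many families. The bundle $3L$ embeds $A$ in a projective space of bounded dimension, as a subvariety of bounded degree. The cycle $V$ has a bounded number of components, with bounded degrees and multiplicities. Integral subvarieties of bounded degree in a given projective space have only finitely many Hilbert polynomials. So $A$, its origin and the components of $V$ are parametrized by finitely many products of Hilbert schemes. In these, the locus where the first two form an abelian variety is open and carries an abelian scheme \cite[Chapter~6]{git}.

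On this abelian scheme take the rigidification of $\cO(1)+[-1]^*\cO(1)$. On the fiber $A$ it equals $6L$. Replacing $L$ by $6L$ multiplies $h(V)$ by $6^{2d+1}$. The theorem now follows from the first paragraph. \qed

\begin{proof}[Proof of Corollary \ref{lefschetz}]
When $V_1$ is primitive, \cite[Section~5]{gu} gives
\[ h(V)=\frac{h^0(L)}{(g+1-2q)!}\,(-1)^q\pair{V_1,L^{g+1-2q}V_1} \, . \]
Since $h^0(L)\geq1$, the corollary follows from Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ak} D.~Abramovich, K.~Karu, \emph{Weak semistable reduction in characteristic 0}. Invent. Math. 139 (2000).

\bibitem{an} Y.~Andr\'e, \emph{Mumford-Tate groups of mixed Hodge structures and the theorem of the fixed part}. Compositio Math. 82 (1992).

\bibitem{bbt} B.~Bakker, Y.~Brunebarbe, J.~Tsimerman, \emph{Quasi-projectivity of images of mixed period maps}. J. Reine Angew. Math. 804 (2023).

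\bibitem{be} A.~Beilinson, \emph{Height pairing between algebraic cycles}. In: Lecture Notes in Math. 1289, Springer, 1987.

\bibitem{bhj} O.~Biesel, D.~Holmes, R.~de Jong, \emph{N\'eron models and the height jump divisor}. Trans. Amer. Math. Soc. 369 (2017).

\bibitem{bl} S.~Bloch, \emph{Height pairings for algebraic cycles}. J. Pure Appl. Algebra 34 (1984).

\bibitem{bbhj} A.M.~Botero, J.I.~Burgos Gil, D.~Holmes, R.~de Jong, \emph{Pure extension of the theta divisor over the moduli space of abelian varieties}. arXiv:2602.22162.

\bibitem{bo} S.~Boucksom, \emph{On the volume of a line bundle}. Internat. J. Math. 13 (2002).

\bibitem{bkk} J.I.~Burgos Gil, J.~Kramer, U.~K\"uhn, \emph{The singularities of the invariant metric on the line bundle of Jacobi forms}. arXiv:1405.3075.

\bibitem{ch} K.C.T.~Chiu, \emph{Ax-Schanuel for variations of mixed Hodge structures}. arXiv:2101.10968.

\bibitem{de} P.~Deligne, \emph{Hodge cycles on abelian varieties}. In: Lecture Notes in Math. 900, Springer, 1982.

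\bibitem{do} K.~Dong, \emph{One complex metric and geometric adelic nefness}. arXiv:2611.09319.

\bibitem{ga} Z.~Gao, \emph{Generic rank of Betti map and unlikely intersections}. Compos. Math. 156 (2020).

\bibitem{gk} Z.~Gao, B.~Klingler, \emph{The Ax-Schanuel conjecture for variations of mixed Hodge structures}. Math. Ann. 388 (2024).

\bibitem{gz1} Z.~Gao, S.~Zhang, \emph{Heights of Ceresa and Gross-Schoen cycles}. arXiv:2407.01304.

\bibitem{gz2} Z.~Gao, S.~Zhang, \emph{Rank of normal functions and Betti strata}. arXiv:2601.11805.

\bibitem{gs} H.~Gillet, C.~Soul\'e, \emph{Arithmetic intersection theory}. Publ. Math. IH\'ES 72 (1990).

\bibitem{gu} K.~Gu, \emph{The Beilinson-Bloch heights of generalized Ceresa cycles}. arXiv:2609.33223.

\bibitem{ha90} R.~Hain, \emph{Biextensions and heights associated to curves of odd genus}. Duke Math. J. 61 (1990).

\bibitem{ha13} R.~Hain, \emph{Normal functions and the geometry of moduli spaces of curves}. In: Handbook of Moduli, Vol.~I, International Press, 2013.

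\bibitem{has} B.~Hassett, \emph{Moduli spaces of weighted pointed stable curves}. Adv. Math. 173 (2003).

\bibitem{it} L.~Illusie, M.~Temkin, \emph{Gabber's modification theorem (log smooth case)}. Expos\'e~X in: Ast\'erisque 363--364 (2014).

\bibitem{jj} M.~Jespers, R.~de Jong, \emph{Chern-Weil theory for line bundles with the family Arakelov metric}. arXiv preprint, 2017.

\bibitem{ka} F.~Kato, \emph{Integral morphisms and log blow-ups}. Israel J. Math. 247 (2022).

\bibitem{ku} K.~K\"unnemann, \emph{Height pairings for algebraic cycles on abelian varieties}. Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

\bibitem{mb} L.~Moret-Bailly, \emph{M\'etriques permises}. In: Ast\'erisque 127 (1985).

\bibitem{mo} A.~Moriwaki, \emph{Semiample invertible sheaves with semipositive continuous hermitian metrics}. Algebra Number Theory 9 (2015).

\bibitem{git} D.~Mumford, J.~Fogarty, F.~Kirwan, \emph{Geometric invariant theory}. Third edition, Springer, 1994.

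\bibitem{mn} M.~Musta\c{t}\u{a}, J.~Nicaise, \emph{Weight functions on non-archimedean analytic spaces and the Kontsevich-Soibelman skeleton}. Algebr. Geom. 2 (2015).

\bibitem{sa} M.~Saito, \emph{Admissible normal functions}. J. Algebraic Geom. 5 (1996).

\bibitem{sz} J.~Steenbrink, S.~Zucker, \emph{Variation of mixed Hodge structure I}. Invent. Math. 80 (1985).

\bibitem{ta} J.~Tate, \emph{Variation of the canonical height of a point depending on a parameter}. Amer. J. Math. 105 (1983).

\bibitem{te} M.~Temkin, \emph{Tame distillation and desingularization by $p$-alterations}. Ann. of Math. 186 (2017).

\bibitem{yu} X.~Yuan, \emph{On volumes of arithmetic line bundles}. Compos. Math. 145 (2009).

\bibitem{yz} X.~Yuan, S.~Zhang, \emph{Adelic line bundles on quasi-projective varieties}. arXiv:2105.13587.

\bibitem{zh93} S.~Zhang, \emph{Admissible pairing on a curve}. Invent. Math. 112 (1993).

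\bibitem{zh95} S.~Zhang, \emph{Positive line bundles on arithmetic varieties}. J. Amer. Math. Soc. 8 (1995).

\bibitem{zh10} S.~Zhang, \emph{Gross-Schoen cycles and dualising sheaves}. Invent. Math. 179 (2010).

\end{thebibliography}

\end{document}
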